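# The metabelian anabelian geometry of arithmetic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every number field is determined by a Galois group which is both metabelian and ramified at only finitely many primes. For every number field $K$ there is an integer $N$ such that, for every multiple $M$ of $N$, the maximal metabelian quotient of $\pi_1(\operatorname{Spec}\mathcal O_K[1/M])$ determines $\mathcal O_K[1/M]$ among all rings $\mathcal O_L[1/M']$. No hypothesis is made on the second number field $L$, and no conjecture is assumed. The key step is to recover the cyclotomic character by comparing the two Poitou–Tate dualities that the group inherits from $K$ and from $L$.

**Contents**

- §0. Introduction/Main results
- §1. The local theory
- §2. Confining the second field
- §3. Proofs of Theorems 1 and 2
- §4. Appendix. Unrestricted ramification

## §0. Introduction/Main results

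Let $K$ be a number field and $S$ a set of nonarchimedean primes of $K$. Let $G_{K,S}$ be the Galois group of the maximal extension of $K$ unramified outside $S$ and the archimedean primes. For finite $S$ this is the fundamental group of the arithmetic curve $\operatorname{Spec}\mathcal O_{K,S}$. When $S$ contains every prime it is the absolute Galois group $G_K$, which determines $K$ by the theorem of Neukirch and Uchida (cf. [Neukirch-Schmidt-Wingberg], Chapter XII). Write $G^m$ for the maximal $m$-step solvable quotient of a profinite group $G$. Our starting point is the following (cf. [Saïdi-Tamagawa], Theorem 1).

**Saïdi–Tamagawa Theorem.** *If $G_K^3\simeq G_L^3$, then $K\simeq L$.*

Saïdi and Tamagawa were looking for quotients small enough to be studied by class field theory and Iwasawa theory, and they asked whether two steps suffice. Even $G_K^2$ involves infinitely many ramified primes, whereas the groups of classical Iwasawa theory involve only finitely many. One is thus led to ask:

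*Is a number field determined by a metabelian Galois group with finite ramification?*

We show that it is.

**Theorem 1.** *For every number field $K$ there is a positive integer $N$ with the following property. Let $M$ be a positive multiple of $N$, $L$ any number field, and $M'$ any positive integer. If the maximal metabelian quotients of $\pi_1(\operatorname{Spec}\mathcal O_K[1/M])$ and $\pi_1(\operatorname{Spec}\mathcal O_L[1/M'])$ are isomorphic, then $\mathcal O_K[1/M]\simeq\mathcal O_L[1/M']$.*

This follows from a more precise statement, in which $D_v$ denotes the decomposition group at $v$ in the abelianisation.

**Theorem 2.** *For every number field $K$ there is a finite Galois extension $K^*/\mathbb Q$ containing $K$ with the following property. Let $Q_0$ be a finite set of at least two prime numbers that split completely in $K^*$. Then there is a positive integer $N$, divisible by the primes in $Q_0$, for which the following holds.*

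*Let $L$ be any number field. Let $S$, $T$ be finite sets of nonarchimedean primes of $K$, $L$ containing all primes dividing $N$. Let*
$$\tau:G_{K,S}^2\overset\sim\to G_{L,T}^2$$
*be an isomorphism of profinite groups, with abelianisation $\tau_1$. Then there is a unique field isomorphism $\sigma:K\overset\sim\to L$ such that $\tau_1(D_v)=D_{\sigma(v)}$ for all primes $v$ above $Q_0$.*

The assignment $\tau\mapsto\sigma$ respects composition, and it returns $\sigma$ when $\tau$ is induced by $\sigma$. We do not assert that every $\tau$ is so induced. A recipe for $N$ is given in §3.

The proof begins with a local theory.

**Theorem 3.** *For every number field $K$ and prime number $p$ there is a positive multiple $N_p$ of $p$ with the following property. Let $L$ be any number field, and let the finite sets $S$, $T$ contain all primes dividing $N_p$. Then every isomorphism $G_{K,S}^2\overset\sim\to G_{L,T}^2$ preserves the $p$-adic cyclotomic character. Its abelianisation carries the union of the decomposition groups at $S$ and infinity onto the corresponding union for $T$.*

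The primes of $S$ make the cohomology of $G_{K,S}$ large at the cyclotomic character. Class groups can produce similar jumps at other characters. In a metabelian group we cannot remove these by passing to further extensions, and we know nothing about the class group of $L$. However, duality on $L$ reflects any such jump to a second character, where we can bound it using the arithmetic of $K$ alone.

With finite ramification we see only finitely many Frobenius elements, so we cannot yet compare $K$ and $L$ by Chebotarev's theorem. In §2 we show by other means that $L$ embeds in the Galois closure of $K$. If $K$ has a complex prime, we use $p$-adic transcendence theory. If $K$ is totally real, we use $L$-values in the cyclotomic tower. After this, finitely many Frobenius elements suffice.

For completeness, §4 proves that $G_K^2$ determines $K$, as asked in Question 1 of [Saïdi-Tamagawa]. That case is much easier, because class groups do not intervene.

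**Questions.** 1) Can $N$ in Theorem 1 be chosen independently of $K$?

2) In Theorem 2, is $\tau_1$ always induced by $\sigma$?

**Relation to other works.**

- The Neukirch–Uchida theorem with restricted ramification is studied in [Ivanov2] and [Shimizu1]. These works use the whole group $G_{K,S}$ and impose density conditions which exclude finite $S$. For finite $S$, [Ivanov1] shows that knowing the cyclotomic character of the whole group allows one to count and locate the primes of $S$. We use this counting idea in 1.4.

- Other small quotients of $G_K$ are treated in [Karshon-Shusterman], [Mao] and [Shimizu2]. All of them have infinite ramification.

- Waldschmidt's rank theorem has been applied to Frobenius elements in anabelian geometry by Takahashi and Shimizu (cf. the introduction of [Shimizu2]). A statement close to Corollary 1.4 is used in the proof of Uchida's conjecture in [OpenAI], and in [Mao]. We do not use the recently announced $p$-adic Schanuel conjecture.

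- Recognising a field from one well-chosen character, as in Lemma 3.1, is an idea from [Cornelissen-de Smit-Li-Marcolli-Smit].

### Notations

- Characters and cohomology are continuous. We fix embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and into each $\overline{\mathbb Q}_p$. We write $B^{(p)}$ for the pro-$p$ part of an abelian profinite group $B$.

- We put $d=[K:\mathbb Q]$. The norm of a prime $v$ is $\mathbf Nv$, and $S_p$ is the set of primes above $p$.

- Outside §4, the sets $S$, $T$ are finite. Their unions with the archimedean primes are $\overline S$, $\overline T$. We call $p$ *invertible* if $S_p\subset S$.

- We put $A=G_{K,S}^1$, with decomposition and inertia subgroups $D_v\supset I_v$. For invertible $p$, the cyclotomic character is $\chi_{K,p}:A\to\mathbb Z_p^\times$.

- For a character $\xi$ of $A$, put
$$n_K(\xi)=\#\{v\in S:\xi(D_v)=1\},\qquad \overline n_K(\xi)=\#\{v\in\overline S:\xi(D_v)=1\}.$$
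Put $\delta(\xi)=1$ if $\xi=1$, and $\delta(\xi)=0$ otherwise. Let $d_K^-(\xi)$ be the number of complex primes plus the number of real primes $v$ with $\xi(D_v)\ne1$.

- If $\xi$ takes values in a finite extension $E$ of $\mathbb Q_p$, put $h(\xi)=\dim_EH^1(G_{K,S},E(\xi))$.

- If $\xi$ takes values in $\mathbb Z_p^\times$, then $\langle\xi\rangle$ is its projection to $1+2p\mathbb Z_p$ along the roots of unity.

- We put $c_p=\dim H^1(G_{K,S_p},\mathbb F_p)$. This depends only on $K$ and $p$.

## §1. The local theory

### 1.1. Cohomology of characters

In this subsection $p$ is invertible and $\chi=\chi_{K,p}$. Since tame inertia is procyclic, for every finite set $R$ of primes we have
$$\dim H^1(G_{K,S_p\cup R},\mathbb F_p)\le c_p+|R|.\tag{1.1}$$

**Proposition 1.1.** *Let $\xi$ be a $p$-adic character of $A$, and $\psi$ a character of finite order.*

(i) *The number $h(\xi)$ depends only on the profinite group $G_{K,S}^2$ and on $\xi$.*

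(ii) *We have $n_K(\xi/\chi)-1\le h(\xi)\le n_K(\xi/\chi)+h(\chi/\xi)+d+1$.*

(iii) *We have $h(\chi\psi)=\overline n_K(\psi)-\delta(\psi)$. In particular, $h(\chi)\ge|S|$.*

(iv) *We have $d_K^-(\psi)\le h(\psi)\le d$.*

(v) *If $\xi$ takes values in $1+p\mathbb Z_p$, then*
$$h(\xi)\le c_p+\#\{v\in S\setminus S_p:\ \xi(I_v)\ne1,\text{ or }\xi=\chi\text{ on }D_v\}.$$

(vi) *Let $p=2$. If characters $\xi_k:A\to\mathbb Z_2^\times$ converge uniformly to $\psi$, then $h(\xi_k)\le d+1$ for large $k$.*

*Proof.* (i) A cocycle amounts to a homomorphism into the metabelian group $E\rtimes E^\times$ lifting $\xi$.

(ii) We apply the Euler characteristic formula and Poitou–Tate duality to $E(\xi)$. They follow by passage to the limit from [Neukirch-Schmidt-Wingberg], (8.7.4) and (8.6.10). By local duality, $H^2(K_v,E(\xi))$ has dimension $1$ if $\xi=\chi$ on $D_v$, and vanishes otherwise, for $v\in S$. Hence
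$$h(\xi)=d_K^-(\xi)+\delta(\xi)+\bigl(n_K(\xi/\chi)-\delta(\xi/\chi)\bigr)+s,\tag{1.2}$$
where $s$ is the dimension of the subspace of $H^1(G_{K,S},E(\chi/\xi))$ that is locally trivial at $S$. Now use $0\le s\le h(\chi/\xi)$.

(iii) Let $K'/K$ be the extension cut out by $\psi$, with group $\Delta$. Kummer theory and finiteness of the class group give
$$H^1(G_{K',S},\mathbb Q_p(1))=\mathcal O_{K',S}^\times\otimes\mathbb Q_p.$$
By the unit theorem, adding the trivial representation to this gives the permutation representation of $\Delta$ on the primes above $\overline S$. Take the $\psi^{-1}$-component.

(iv) The lower bound follows from (1.2). By class field theory, $H^1(G_{K,S},E(\psi))$ embeds in $\operatorname{Hom}_\Delta(K'\otimes\mathbb Q_p,E(\psi))$. This has dimension $d$ by the normal basis theorem.

(v) Let $R$ be the set in the statement. For $v\in S\setminus(S_p\cup R)$, the restriction of a cocycle to inertia is a Frobenius-equivariant map $\mathbb Z_p(1)\to\mathbb Q_p(\xi)$, hence is zero. Thus $h(\xi)$ is the rank of $H^1(G_{K,S_p\cup R},\mathbb Z_p(\xi))$. Reduce modulo $p$ and apply (1.1).

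(vi) A $\mathbb Z_2$-valued cocycle is a homomorphism into the pro-$2$ group $\mathbb Z_2\rtimes\mathbb Z_2^\times$. By (1.1), the maximal pro-$2$ quotient of $G_{K,S}$ has a finite number $g$ of generators. Evaluation on them identifies the cocycles for $\xi_k$ with a direct summand of $\mathbb Z_2^g$. A limit of cocycles for the $\xi_k$ is a cocycle for $\psi$. By compactness of the Grassmannians, the ranks are eventually at most the rank for $\psi$, which is at most $h(\psi)+1$. ∎

**Lemma 1.2.** (i) *For $v\in S$, the group $\chi(D_v)$ is infinite.*

(ii) *For $v\in S\setminus S_p$, the group $D_v^{(p)}$ is generated by two elements, and its torsion subgroup is $I_v^{(p)}$. The latter is cyclic, and is trivial unless $\mu_p\subset K_v$.*

(iii) *For $v\in S_p$, the group $D_v^{(p)}$ is generated by $[K_v:\mathbb Q_p]+2$ elements.*

(iv) *The kernel of $\prod_{v\in S}\mathcal O_v^\times\to A$ is contained in the closure of $\mathcal O_K^\times$.*

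*Proof.* Assertion (i) holds because $K_v$ contains only finitely many roots of unity. In (ii), the group $D_v^{(p)}$ is a quotient of $\mu_{p^\infty}(K_v)\times\mathbb Z_p$. It is infinite by (i), so the kernel lies in the first factor. Assertions (iii) and (iv) are standard class field theory. ∎

### 1.2. Frobenius elements in $\mathbb Z_p$-extensions

Let $\mathcal L\subset\overline{\mathbb Q}_p$ be the $\mathbb Q$-vector space of $p$-adic logarithms of algebraic numbers that are $p$-adic units. We use the following (cf. [Waldschmidt]; [Dasgupta], Theorem 5.1).

**Waldschmidt–Masser Theorem.** *Let $Z$ be a $t\times s$ matrix over $\mathcal L$ of rank less than $ts/(t+s)$. After multiplication on both sides by invertible rational matrices, $Z$ has a zero block of size $t'\times s'$ with $t'/t+s'/s>1$.*

**Lemma 1.3.** *Let $F$ be a product of number fields, of dimension $n$ over $\mathbb Q$, and let $\iota$ run over the algebra homomorphisms $F\to\overline{\mathbb Q}$. Let $q_1,\dots,q_t$ be distinct primes different from $p$, and let $x_j\in F^\times$ be a unit outside $q_j$. Suppose that $c_\iota\in\overline{\mathbb Q}_p$ satisfy*
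$$\sum_\iota c_\iota\log\iota(x_j)=0\qquad(1\le j\le t).$$
*Then, for all but at most $n(n-1)$ indices $j$,*
$$\sum_\iota c_\iota\operatorname{ord}_{\mathfrak Q}\iota(x_j)=0\quad\text{for every prime $\mathfrak Q$ of $\overline{\mathbb Q}$ above $q_j$.}$$

*Proof.* We first recall a consequence of the theorem that goes back to Emsalem. If $\gamma_1,\dots,\gamma_s$ are linearly independent over $\mathbb Q$, then the solutions $y\in\mathcal L^s$ of $\sum\gamma_ky_k=0$ form a $\mathbb Q$-space of dimension at most $s(s-1)$.

This is clear for $s=1$. In general, suppose there are $u=s(s-1)+1$ independent solutions. Their matrix has rank at most $s-1<us/(u+s)$, so we obtain a zero block of size $u'\times s'$. Independence of the rows gives $0<s'<s$. We then have
$$u'>u(s-s')/s>(s-s')(s-s'-1)$$
independent solutions of an equation of the same kind in $s-s'$ unknowns. This contradicts the induction hypothesis.

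Now write $c_\iota=\sum_{k=1}^s\gamma_ka_{k,\iota}$, with $s\le n$, with $a_{k,\iota}\in\mathbb Z$, and with the $\gamma_k$ linearly independent over $\mathbb Q$. By the above, the kernel $Y$ of
$$\mathbb Q^t\to\mathcal L^s,\qquad e\mapsto\Bigl(\sum_{j,\iota}e_ja_{k,\iota}\log\iota(x_j)\Bigr)_k$$
has codimension at most $n(n-1)$. So, for all but that many $j$, some $e\in Y\cap\mathbb Z^t$ has $e_j\ne0$. For each $k$, the number $\prod_{i,\iota}\iota(x_i)^{e_ia_{k,\iota}}$ is a $p$-adic unit with logarithm zero, hence a root of unity. Taking its valuation at $\mathfrak Q\mid q_j$ gives $\sum_\iota a_{k,\iota}\operatorname{ord}_{\mathfrak Q}\iota(x_j)=0$. Multiply by $\gamma_k$ and sum. ∎

Class field theory identifies the homomorphisms $\alpha:G_K\to\mathbb Q_p$ with the linear forms $f_\alpha$ on $K\otimes\mathbb Q_p$ that vanish on $\log\mathcal O_K^\times$. All of them factor through $A$ when $p$ is invertible. Write $f_\alpha=\sum_\iota c_\iota\iota$. We choose the sign so that
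$$k\,\alpha(\operatorname{Frob}_v)=\sum_\iota c_\iota\log\iota(x)\qquad\text{if }v\nmid p,\ (x)=v^k.\tag{1.3}$$

Suppose that $q$ splits completely in $K$ and that $v\mid q$. For each $\mathfrak Q\mid q$ there is exactly one embedding $\iota_{\mathfrak Q}$ with $\iota_{\mathfrak Q}^{-1}(\mathfrak Q)=v$. Moreover,
$$\sum_\iota c_\iota\operatorname{ord}_{\mathfrak Q}\iota(x)=k\,c_{\iota_{\mathfrak Q}},\qquad \iota_{g\mathfrak Q}=g\iota_{\mathfrak Q}\quad(g\in G_{\mathbb Q}),\tag{1.4}$$
where $\operatorname{ord}_{\mathfrak Q}(q)=1$.

**Corollary 1.4.** *Let $\xi:G_K\to\mathbb Z_p^\times$ have infinite order. At most $d(d-1)$ prime numbers $q\ne p$ split completely in $K$ and lie below a prime $v$ with $\xi(D_v)=1$.*

*Proof.* Apply Lemma 1.3 to $\alpha=\log\xi$. If there were more such $q$, then (1.4) would give $c_\iota=0$ for all $\iota$. ∎

### 1.3. Recovering the cyclotomic character

Until the end of §3, we fix an isomorphism $\tau:G_{K,S}^2\overset\sim\to G_{L,T}^2$ and use it to identify the two abelianisations. Thus $A$ contains subgroups $D_v$ for $v\in\overline S$ and $D_w$ for $w\in\overline T$. By Proposition 1.1(i), $h(\xi)$ may be computed on either side. We say that an integer is *inverted* if both $S$ and $T$ contain all primes dividing it.

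Put $m=c_2+2d^2+2d+5$. Choose distinct odd primes $q_1,\dots,q_m,q_1',\dots,q_m'$ that split completely in $K$ and satisfy
$$\Bigl(\frac{q_j'}{q_i}\Bigr)=-1\iff i=j.\tag{1.5}$$
To do so, choose the $q_i$ first. They are unramified in the Galois closure of $K$, so Chebotarev's theorem supplies the $q_j'$. Put $N_2=2\prod_iq_iq_i'$.

**Lemma 1.5.** *Assume that $N_2$ is inverted.*

(i) *We have $[L:\mathbb Q]\le2d$.*

(ii) *If $p$ is inverted and $\theta=\chi_{L,p}/\chi_{K,p}$ has finite order, then $\theta=1$.*

*Proof.* (i) Let $\psi$ be the character of $L(\sqrt{-1})/L$. Proposition 1.1(iv), applied on both sides, gives $r_1(L)+r_2(L)\le h(\psi)\le d$.

(ii) Suppose $\theta\ne1$. Let $X\subset\overline S$ and $Y\subset\overline T$ consist of the primes on whose decomposition groups $\theta$ is nontrivial. Let $\psi$ be a character of finite order that is trivial on all these groups. Compute $h(\chi_{K,p}\psi)-h(\chi_{L,p}\psi)$ on both sides by Proposition 1.1(iii). We obtain
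$$|X|-\delta(\psi)+\delta(\theta\psi)=-|Y|+\delta(\psi)-\delta(\psi/\theta).$$
Taking $\psi=1$ gives $|X|+|Y|=2$. Any admissible $\psi\ne1$ would give $|X|+|Y|\le0$.

Such a $\psi$ exists. Indeed, by (i) and Lemma 1.2, two decomposition groups span a subspace of $A/A^2$ of dimension at most $4d+4$. The extensions $K(\sqrt{q_i})$ and $K(\sqrt{q_i'})$ show that $\dim A/A^2\ge2m>4d+4$. Here $A^2$ denotes the subgroup of squares. ∎

**Proposition 1.6.** *If $N_2$ is inverted, then $\chi_{K,2}=\chi_{L,2}$.*

*Proof.* Write $\chi_K$, $\chi_L$ for the two characters. Put
$$\theta=\chi_L/\chi_K,\qquad R=\{v\in S:\theta(D_v)\ne1\}.$$

*Step 1. We have $n_L(\theta)\le n_K(\theta)+2d+3$.*

Write $\theta=\psi\langle\theta\rangle$ with $\psi^2=1$, and put $\theta_k=\psi\langle\theta\rangle^{2^k}$. The characters $\theta_k$ have the same kernel as $\theta$ and converge to $\psi$. Apply Proposition 1.1(ii) to $\chi_K\theta_k$, using the lower bound for $L$ and the upper bound for $K$:
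$$n_L(\theta)-1\le n_L(\theta_k/\theta)-1\le h(\chi_K\theta_k)\le n_K(\theta)+h(\theta_k^{-1})+d+1.$$
For large $k$, Proposition 1.1(vi) gives the claim.

*Step 2. We have $|R|\le h(\theta)+4d+4$.*

Apply Proposition 1.1(iii) for $K$ and the upper bound in Proposition 1.1(ii) for $L$:
$$|S|\le h(\chi_K)\le n_L(\theta)+h(\theta)+2d+1.$$
Now use Step 1 and $|R|=|S|-n_K(\theta)$.

*Step 3. One of $\theta$ and $\theta/\chi_K$ has finite order.*

Let $W$ be the image of $H^1(G_{K,S},\mathbb Z_2(\theta))$ in $H^1(G_{K,S},\mathbb F_2)$. Its dimension is at least $h(\theta)$. At a prime $v\in S\setminus(R\cup S_2)$, a cocycle restricts to a homomorphism $G_{K_v}\to\mathbb Z_2$, which is unramified. Hence
$$W\subset H:=H^1(G_{K,R\cup S_2},\mathbb F_2).$$
By (1.1) and Step 2,
$$\dim H/W\le c_2+4d+4.\tag{1.6}$$

Suppose that both $\theta$ and $\theta/\chi_K$ have infinite order. Let $I$ be the set of $i$ for which both characters are nontrivial on $D_v$ for every $v\mid q_iq_i'$. By Corollary 1.4,
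$$|I|\ge m-2d(d-1)=c_2+4d+5.$$
For $i\in I$, choose $v_i\mid q_i$. The Kummer classes of $q_i$ and $q_i'$, for $i\in I$, lie in $H$. By (1.5), their images span $\prod_{i\in I}H^1(K_{v_i},\mathbb F_2)$.

On the other hand, the cokernel of
$$H^1(K_{v_i},\mathbb Z_2(\theta))\to H^1(K_{v_i},\mathbb F_2)$$
is the $2$-torsion of $H^2(K_{v_i},\mathbb Z_2(\theta))$. By local duality, this $H^2$ is the module of coinvariants of $\mathbb Z_2(\theta/\chi_K)$. It is finite because $i\in I$, and nonzero because $\theta/\chi_K\equiv1\bmod2$. So $W$ maps into a proper subspace of each factor. Therefore $\dim H/W\ge|I|$, contrary to (1.6).

*Step 4. End of proof.*

Suppose that $\theta=\chi_K\psi'$ with $\psi'$ of finite order. Then $R=S$ by Lemma 1.2(i). Step 2 and Proposition 1.1(iii) give $|S|\le n_K(\psi')+5d+4$. So $\psi'$ ramifies at no more than $5d+4$ primes of $S$.

The character $\chi_L=\chi_K^2\psi'$ agrees with $\chi_K$ on no $D_v$ with $v\in S$. Proposition 1.1(iii) and (v) therefore give
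$$2m\le|T|\le h(\chi_L)\le c_2+5d+4,$$
which is false. Thus $\theta$ has finite order, and Lemma 1.5(ii) applies. ∎

**Corollary 1.7.** *If $N_2$ is inverted, then $K$ and $L$ have the same signature, and*
$$\bigcup_{v\in\overline S}D_v=\bigcup_{w\in\overline T}D_w.\tag{1.7}$$

*Proof.* By Propositions 1.6 and 1.1(iii), we have $\overline n_K(\psi)=\overline n_L(\psi)$ for all $\psi$ of finite order. These numbers are the Fourier coefficients of two measures on $A$: the sum of the Haar probability measures of the $D_v$, and the corresponding sum for the $D_w$. So the measures agree, and so do their supports. This is (1.7).

Next, let $\psi$ be a primitive Dirichlet character of large $2$-power conductor, regarded as a function of the common cyclotomic character. By Lemma 1.2(i), only archimedean primes contribute to $\overline n(\psi)$. We obtain $r_1+r_2$ if $\psi$ is even, and $r_2$ if $\psi$ is odd. ∎

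For an odd prime $p$, let $N_p$ be the product of $pN_2$ and $c_p+d^2+3d+2$ distinct prime numbers that split completely in $K(\mu_p)$.

**Proposition 1.8.** *If $p$ is odd and $N_p$ is inverted, then $\chi_{K,p}=\chi_{L,p}$.*

*Proof.* Let $m_K$ be the number of $v\in S\setminus S_p$ with $\mu_p\subset K_v$, and define $m_L$ likewise. Let $J$ be the subgroup generated by the elements of order $p$ in the set (1.7). Since $\mathcal O_K^\times$ has at most $d$ generators, Lemma 1.2(iv) gives $\dim J\ge m_K-d$. Lemma 1.2(ii) and (iii), applied to $L$, give $\dim J\le m_L+3d$. Thus $m_L\ge m_K-4d$.

Put $\xi=\langle\chi_{L,p}\rangle$. Its values lie in a torsion-free pro-$p$ group, so it is unramified outside $p$ over $K$. Proposition 1.1(iii) for $L$ and (v) for $K$ give
$$m_K-4d-1\le m_L-1\le h(\xi)\le c_p+\#\{v\in S\setminus S_p:\xi=\chi_{K,p}\text{ on }D_v\}.$$
Each prime counted on the right satisfies $\mu_p\subset K_v$, and $\xi/\langle\chi_{K,p}\rangle$ is trivial on its decomposition group. Hence this character is trivial at all but $c_p+4d+1$ of the $m_K$ primes. By the choice of $N_p$ and Corollary 1.4, it has finite order. Lemma 1.5(ii) finishes the proof. ∎

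Theorem 3 follows from Propositions 1.6 and 1.8 and Corollary 1.7.

### 1.4. Correspondence of decomposition groups

Take the ray class field of $K$ modulo $8\infty$. Adjoin $\mu_{12}$, $\sqrt2$, $\sqrt[3]3$, and the sixth roots of the units of $K$. Let $K^*$ be the Galois closure over $\mathbb Q$ of the resulting field. We call a prime number *special* if it splits completely in $K^*$.

**Proposition 1.9.** *Let $q$ be special, and assume that $3N_q$ is inverted. Then $q$ splits completely in $L$. There is a bijection $\phi$ from the primes of $K$ above $q$ to those of $L$ above $q$ such that $D_v=D_{\phi(v)}$. Moreover, $\phi(v)$ is the only $w\in\overline T$ with $I_v^{(2)}\subset D_w$.*

*Proof.* Fix $l\in\{2,3\}$. Let $\kappa$ be a Dirichlet character of conductor $q$ and order $l$. By Proposition 1.8, it defines the same character of $A$ on both sides. Since $l$ and $-1$ are $l$-th powers modulo $q$, it is trivial on the decomposition groups above $l$ and infinity.

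Let $x$ belong to $\overline S$ or $\overline T$, and let $t\in D_x$ have finite $l$-power order and satisfy $\kappa(t)\ne1$. Then $x\nmid l\infty$, so $t\in I_x^{(l)}$ by Lemma 1.2(ii). It follows that
$$x\mid q,\qquad t\text{ generates }I_x^{(l)}.\tag{1.8}$$

For $v\mid q$, choose a generator $t_v$ of $I_v^{(l)}$. We have $\kappa(t_v)\ne1$, since $K_v=\mathbb Q_q$. The $d$ groups $I_v^{(l)}$ are distinct. Otherwise the kernel in Lemma 1.2(iv) would contain an element whose $v$-component is not an $l$-th power, whereas every global unit is an $l$-th power in $K_v$.

By (1.7) and (1.8), each $I_v^{(l)}$ equals $I_w^{(l)}$ for some $w\mid q$. As $[L:\mathbb Q]=d$, the prime $q$ splits completely in $L$, and we obtain a bijection $\phi_l$. By (1.8), the element $t_v$ lies in exactly one decomposition group on each side.

Let $g$ lie in the prime-to-$l$ part of $D_v$. By (1.7), $t_vg$ lies in some $D_w$. This group then contains both $t_v$ and $g$, so $w=\phi_l(v)$. The same argument applies in the other direction. Hence $D_v$ and $D_{\phi_l(v)}$ have the same prime-to-$l$ part.

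For $l=3$ this shows that $I_v^{(2)}\subset D_{\phi_3(v)}$, so $\phi_2=\phi_3$. Combining the two values of $l$ gives the result. ∎

## §2. Confining the second field

We now show that $L$ embeds in the Galois closure of $K$.

### 2.1. Fields with a complex prime

**Proposition 2.1.** *Assume that $K$ is not totally real. Assume that $3N_q$ is inverted for more than $2d(2d-1)$ special primes $q$. Then $K\simeq L$.*

*Proof.* We first choose $\alpha:A\to\mathbb Q_2$ such that $f_\alpha$ does not factor through the trace to any proper subfield $F$ of $K$.

For such an $F$ we have $r_2(K)>r_2(F)$, because $r_2(K)>0$ and $r_2(K)\ge[K:F]r_2(F)$. So the units of norm $1$ in $K/F$ have rank
$$d-[F:\mathbb Q]-r_2(K)+r_2(F)<d-[F:\mathbb Q].$$
These units and the units of $F$ generate a subgroup of finite index in $\mathcal O_K^\times$. Their logarithms lie in the two summands of
$$K\otimes\mathbb Q_2=\operatorname{Ker}(\operatorname{Tr}_{K/F})\oplus(F\otimes\mathbb Q_2),$$
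respectively. Hence the span of $\log\mathcal O_K^\times$ does not contain the first summand. The forms $f_\alpha$ that factor through $\operatorname{Tr}_{K/F}$ therefore make up a proper subspace. There are only finitely many $F$, so the required $\alpha$ exists.

Let $(c_\iota)$ and $(c'_{\iota'})$ be the coefficients of $\alpha$ over $K$ and over $L$. For each of the given $q$, choose $v\mid q$ and put $w=\phi(v)$. On $D_v=D_w$, the homomorphism $\alpha$ is a multiple of $\log\chi_{K,2}=\log\chi_{L,2}$. Since $\mathbf Nv=\mathbf Nw=q$, it follows that
$$\alpha(\operatorname{Frob}_v)=\alpha(\operatorname{Frob}_w).$$
Choose $k>0$ with $v^k=(x_q)$ and $w^k=(y_q)$. By (1.3),
$$\sum_\iota c_\iota\log\iota(x_q)-\sum_{\iota'}c'_{\iota'}\log\iota'(y_q)=0.$$

Apply Lemma 1.3 to the algebra $K\times L$, which has dimension $2d$. Its conclusion holds for at least one $q$. By (1.4), there are then embeddings $\iota$ of $K$ and $\iota'$ of $L$ with
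$$c_{g\iota}=c'_{g\iota'}\qquad(g\in G_{\mathbb Q}).$$
This function of $g$ is right invariant under $G_{\iota K}$ and $G_{\iota'L}$, hence under $G_{\iota K\cap\iota'L}$. So $f_\alpha$ factors through the trace to $\iota^{-1}(\iota K\cap\iota'L)$. By the choice of $\alpha$, we have $\iota K\subset\iota'L$. The degrees are equal, so $K\simeq L$. ∎

### 2.2. Totally real fields

We use the following refinement of the class number formula. It is the case of a faithful character in [Dasgupta-Kakde], Theorem 1.4 (Kurihara's conjecture), and goes back to work of Wiles.

**Class group formula.** *Let $K$ be totally real, and let $\psi$ be a totally odd character of $2$-power order, cutting out $H/K$. Let $S'$ be a finite set of primes of $K$, unramified in $H$, with at least two different residue characteristics. Let $\operatorname{Cl}^{S'}(H)$ be the ray class group modulo the product of the primes above $S'$. Let $r$ be an odd prime, and $\mathcal O$ the ring of integers of a finite extension of $\mathbb Q_r$ containing the values of $\psi$. Then the $\psi^{-1}$-component of $\operatorname{Cl}^{S'}(H)\otimes\mathcal O$ has length*
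$$\operatorname{ord}_{\mathcal O}\Bigl(L(0,\psi)\prod_{v\in S'}(1-\psi(v)\mathbf Nv)\Bigr).$$

**Proposition 2.2.** *Assume that $K$ is totally real and that $N_2$ is inverted. Then the zeta functions of $K$ and $L$ agree after the Euler factors at $S$ and $T$ are removed. In particular, $K$ and $L$ have the same Galois closure.*

*Proof.* By Corollary 1.7, $L$ is totally real of degree $d$. Let $X_n$ be the set of odd primitive Dirichlet characters modulo $2^n$. For $\lambda\in X_n$, the restrictions $\lambda_K$ and $\lambda_L$ are the same character of $A$, by Proposition 1.6. We always take $n$ large, so that they ramify at all primes above $2$. Put
$$\Lambda_K(\lambda)=L(0,\lambda_K)\prod_{v\in S\setminus S_2}(1-\lambda(\mathbf Nv)\mathbf Nv).$$
Define $\Lambda_L$ similarly using $T$, and put $u(\lambda)=\Lambda_K(\lambda)/\Lambda_L(\lambda)$.

By the Siegel–Klingen theorem, $u(\lambda)\in\mathbb Q(\lambda)^\times$ and $u(\lambda^a)=g_a(u(\lambda))$ for odd $a$. Here $g_a$ is the automorphism $\zeta\mapsto\zeta^a$ of $\mathbb Q(\mu_{2^\infty})$.

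*Step 1. The number $u(\lambda)$ is a unit outside the finite set $\Sigma$ of prime numbers below $S$ or $T$.*

Let $E$ be the completion of $\mathbb Q(\lambda)$ at a prime above $r\notin\Sigma$, and $\mathcal O$ its ring of integers. Let $H/K$ be the extension cut out by $\lambda_K$. Its degree is prime to $r$, so
$$H^1\bigl(G_{K,S},(E/\mathcal O)(\lambda^{-1})\bigr)$$
is dual to the $\lambda^{-1}$-component of $(G_{H,S}^1)^{(r)}\otimes_{\mathbb Z_r}\mathcal O$.

By class field theory, this is the same component of $\operatorname{Cl}^{S\setminus S_2}(H)\otimes\mathcal O$. Indeed, all ramification in the pro-$r$ part is tame. The primes above $2$ contribute nothing, since their inertia groups in $H/K$ act trivially on residue fields, while $\lambda_K$ is nontrivial on them.

The displayed group thus has length $\operatorname{ord}_{\mathcal O}\Lambda_K(\lambda)$. As in Proposition 1.1(i), it depends only on the metabelian quotient. So its length is also $\operatorname{ord}_{\mathcal O}\Lambda_L(\lambda)$.

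*Step 2. An identity between values at $s=1$.*

Every nonarchimedean decomposition group in $\operatorname{Gal}(\mathbb Q(\mu_{2^\infty})/\mathbb Q)$ is open. Choose an odd integer $a>1$ such that $g_a$ fixes all primes above $\Sigma$. By Step 1, $u(\lambda^a)/u(\lambda)$ is a global unit. Its quotient $\rho(\lambda)$ by its complex conjugate is therefore a root of unity, by Kronecker's theorem. Hence
$$\rho(\lambda^a)=g_a(\rho(\lambda))=\rho(\lambda)^a.$$
Equivalently, the function $\Phi=u/\overline u$ satisfies
$$\Phi(\lambda^{a^2})\,\Phi(\lambda)^a\,\Phi(\lambda^a)^{-a-1}=1.\tag{2.1}$$
The functions satisfying (2.1) form a group. It contains the nonzero constants and the functions $\lambda\mapsto\lambda(D)$ for rational $D$ prime to $2$.

The functional equation says that $L(0,\lambda_K)$ is a real multiple of $W(\lambda_K)\overline{L(1,\lambda_K)}$, where $W$ is the root number. We have
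$$W(\lambda_K)/W(\lambda_L)=W(V\otimes\lambda),\qquad V=\operatorname{Ind}_K^{\mathbb Q}1-\operatorname{Ind}_L^{\mathbb Q}1.$$
The virtual representation $V$ has dimension $0$, and its determinant takes values $\pm1$. The local factors of $W(V\otimes\lambda)$ are as follows (cf. [Deligne], 4.16 and §5).

- At infinity the factor is $1$.
- At an odd prime $p$ it is a constant times a fixed power of $\lambda(p)$, by the formula for unramified twists. It is $1$ if $V$ is unramified at $p$.
- At $2$ it is a value of $\det V$ once $n$ is large, by the formula for highly ramified twists.

Finally, $1-\lambda(\mathbf Nv)\mathbf Nv=-\lambda(\mathbf Nv)\mathbf Nv\,\bigl(1-\overline{\lambda(\mathbf Nv)}/\mathbf Nv\bigr)$. So there are constants $w_0$ and $D$ such that $u(\lambda)$ is a real multiple of $w_0\lambda(D)\overline{F(\lambda)}$, where
$$F(\lambda)=L_S(1,\lambda_K)/L_T(1,\lambda_L).$$
The subscripts indicate omitted Euler factors. Consequently (2.1) also holds for $\Phi=F/\overline F$.

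*Step 3. Approximation by finite Euler products.*

Let $y>\max\Sigma$. Removing from $L(s,\lambda_K)$ the factors above all primes $p\le y$ gives an entire function
$$L^{>y}(s,\lambda_K)=1+\sum_{k>y}a_k\lambda(k)k^{-s}.$$
Here $0\le a_k\ll k^\varepsilon$, uniformly in $y$, where we take $\varepsilon=1/(12d)$. We claim that
$$\limsup_{n\to\infty}\frac1{|X_n|}\sum_{\lambda\in X_n}|L^{>y}(1,\lambda_K)-1|^2\ll y^{-1/2}.\tag{2.2}$$

Put $x=2^{3nd}$ and $b_k=a_ke^{-k/x}/k$. Apply Mellin inversion, shift to the critical line, and use the convexity bound. This gives
$$L^{>y}(1,\lambda_K)=1+\sum_{k>y}b_k\lambda(k)+O_y(2^{nd}x^{-1/2}),$$
and the error tends to zero. The set $X_n$ contains a quarter of all characters modulo $2^n$. By orthogonality, the mean square of the sum over $X_n$ is at most
$$4\sum_{c\bmod2^n}\Bigl(\sum_{k>y,\ k\equiv c}b_k\Bigr)^2.$$
In each inner sum, the terms with $k>2^n$ contribute $O(x^\varepsilon/2^n)$. The whole expression is therefore
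$$\ll\sum_{k>y}k^{2\varepsilon-2}+x^{2\varepsilon}/2^n\ll y^{-1/2}+2^{-n/2}.$$
This proves (2.2). The same estimate holds for $L$.

*Step 4. Separating the Euler factors.*

For odd $p$, the Euler factor of $F$ at $p$ is $F_p(\lambda(p))$, where
$$F_p(z)=\frac{\prod_{w\mid p,\ w\notin T}(1-(z/p)^{f_w})}{\prod_{v\mid p,\ v\notin S}(1-(z/p)^{f_v})}=\exp\sum_{k\ge1}\beta_{p,k}z^k.$$
Here $f_v$, $f_w$ are the residue degrees, and the $\beta_{p,k}$ are real. For $|z|=1$ put
$$\Phi_p(z)=F_p(z)/\overline{F_p(z)},\qquad \Xi_p(z)=\Phi_p(z^{a^2})\Phi_p(z)^a\Phi_p(z^a)^{-a-1}.$$
The map $\lambda\mapsto\lambda^a$ permutes $X_n$, and $|z/|z|-1|\le2|z-1|$ for $z\ne0$. So Step 2 and (2.2) imply
$$\lim_{y\to\infty}\limsup_{n\to\infty}\frac1{|X_n|}\sum_{\lambda\in X_n}\Bigl|\prod_{2<p\le y}\Xi_p(\lambda(p))-1\Bigr|=0.$$

For a fixed positive rational number $c\ne1$ prime to $2$, the mean of $\lambda(c)$ over $X_n$ is zero for large $n$. By Weyl's criterion, the vectors $(\lambda(p))_{2<p\le y}$ become equidistributed on the torus. It follows that
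$$\lim_{y\to\infty}\prod_{2<p\le y}\int\Xi_p=1,$$
where we integrate over the unit circle with its probability measure. Each integral has absolute value at most $1$, so each has absolute value $1$. Hence every $\Xi_p$ is constant.

Suppose that $F_p\ne1$, and let $k$ be least with $\beta_{p,k}\ne0$. The continuous logarithm of $\Xi_p$ given by the above series has $k$-th Fourier coefficient $a\beta_{p,k}\ne0$. This is a contradiction.

Thus all Euler factors agree. In particular, with finitely many exceptions, the same prime numbers split completely in $K$ and in $L$. Chebotarev's theorem gives the last assertion. ∎

## §3. Proofs of Theorems 1 and 2

**Lemma 3.1.** *Let $F/\mathbb Q$ be a finite Galois extension in which $K$ and $L$ embed. Let $\iota$, $\iota'$ run over their embeddings in $F$. For $x\in F^\times$, write $[x]:G_F\to\{\pm1\}$ for the Kummer character of $x$. Let $\pi\in K^\times$ and $\pi'\in L^\times$. Assume that the characters $[\iota\pi]$ are distinct, and that*
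$$\sum_\iota[\iota\pi]=\sum_{\iota'}[\iota'\pi'].\tag{3.1}$$
*Then there is an isomorphism $\sigma:K\overset\sim\to L$ with $[\iota'\pi']=[\iota'\sigma\pi]$ for all $\iota'$.*

*Proof.* By linear independence of characters, there is a unique bijection $\iota'\mapsto\iota$ with $[\iota'\pi']=[\iota\pi]$. By uniqueness it is $\operatorname{Gal}(F/\mathbb Q)$-equivariant. It is therefore given by composition with an isomorphism $\sigma$. ∎

*Proof of Theorem 2.* Let $K^*$ be as in 1.4. Let $\Omega$ be the compositum of the quadratic extensions of $K^*$ unramified outside $2$, $Q_0$ and infinity. This is a finite Galois extension of $\mathbb Q$.

Choose a set $Q\supset Q_0$ of finitely many, and more than $2d(2d-1)$, special primes. By Chebotarev's theorem, we may arrange that every element of $\operatorname{Gal}(\Omega/K^*)$ is the Frobenius element at a prime of $K^*$ above $Q\setminus Q_0$. Put
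$$N=3\prod_{q\in Q}N_q.$$
This depends only on $K$ and $Q_0$, and is divisible by $N_2$.

Let $L,S,T,\tau$ be as in the theorem. By Proposition 2.1 or 2.2, the field $L$ embeds in $K^*$. Proposition 1.9 gives a bijection $\phi$ between the primes above $Q$.

Let $v$ be a prime of $K$ above $Q_0$. By the definition of $K^*$, it has a totally positive generator $\pi_v\equiv1\bmod8$. The quadratic character $\eta_v$ of $A$ attached to $\pi_v$ is ramified only at $v$. It is trivial on the decomposition groups above $2$ and infinity.

We claim that, over $L$, the only odd prime at which $\eta_v$ ramifies is $\phi(v)$. It does ramify there, since $I_v^{(2)}=I_{\phi(v)}^{(2)}$. Conversely, let $w\in T$ be odd, and let $t\in I_w^{(2)}$ satisfy $\eta_v(t)=-1$. By (1.7), $t\in D_x$ for some $x\in\overline S$. Necessarily $x\nmid2\infty$. As $t$ has finite order, it lies in $I_x^{(2)}$. Thus $x=v$ and $t$ generates $I_v^{(2)}$. Proposition 1.9 gives $w=\phi(v)$.

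Now let $v$, $v'$ lie above two different elements of $Q_0$. Put $\pi=\pi_v\pi_{v'}$ and $\eta=\eta_v\eta_{v'}$, and let $\pi'\in L^\times$ represent $\eta$ over $L$. The characters $[\iota\pi]$ of $G_{K^*}$ have different ramification, so they are distinct. By the claim, all the $[\iota\pi]$ and $[\iota'\pi']$ factor through $\operatorname{Gal}(\Omega/K^*)$.

At a Frobenius element above $q\in Q\setminus Q_0$, the two sides of (3.1) are
$$\sum_{x\mid q\text{ in }K}\eta(\operatorname{Frob}_x)\qquad\text{and}\qquad\sum_{w\mid q\text{ in }L}\eta(\operatorname{Frob}_w).$$
Each term is $1$ or $-1$ according as $\eta$ is trivial or not on the decomposition group. So the sums agree by Proposition 1.9. By the choice of $Q$, this proves (3.1).

Lemma 3.1 now gives $\sigma:K\overset\sim\to L$. Comparing ramification above $Q_0$, we find that
$$\sigma(v)=\phi(v),\qquad\sigma(v')=\phi(v').$$
An automorphism of $K$ fixing a prime with completion $\mathbb Q_q$ is trivial. So either equality alone determines $\sigma$. Since $|Q_0|\ge2$, changing $v$ and $v'$ one at a time shows that $\sigma$ does not depend on the pair. It therefore induces $\phi$ on all primes above $Q_0$.

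Finally, by Proposition 1.9, $\phi(v)$ is the only $w\in T$ with $D_w=D_v$. This gives the uniqueness of $\sigma$. ∎

*Proof of Theorem 1.* Take $N$ from Theorem 2, for any choice of $Q_0$. By class field theory, the pro-$p$ part of the abelianisation of $\pi_1(\operatorname{Spec}\mathcal O_K[1/M])$ is infinite exactly when $p\mid M$. The same holds for $L$ and $M'$. So $M$ and $M'$ have the same prime factors, and Theorem 2 applies. The resulting isomorphism $K\simeq L$ identifies the two rings. ∎

## §4. Appendix. Unrestricted ramification

**Proposition 4.1.** *If $G_K^2\simeq G_L^2$, then $K\simeq L$.*

*Proof.* We adapt Neukirch's method of Brauer groups, in the spirit of [Saïdi-Tamagawa], Lemma 1.16. Put $A=G_K^1$ and $P=\operatorname{Ker}(G_K^2\to A)$. For an open subgroup $B\subset A$, let $\widetilde B\subset G_K^2$ be its inverse image and $K_B$ its fixed field. Put
$$\mathcal B(B)=\operatorname{Ker}\bigl(H^2(\widetilde B,\mathbb F_2)\to H^2(P,\mathbb F_2)\bigr).$$
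The Hochschild–Serre spectral sequence gives an exact sequence, with coefficients in $\mathbb F_2$:
$$H^1(P)^B\to H^2(B)\to\mathcal B(B)\to H^1(B,H^1(P))\to H^3(B).$$
Compare it with the corresponding sequence for $G_{K_B}$. We have $H^1(P)=H^1(G_{K^{\rm ab}})$ and $H^2(G_{K^{\rm ab}})=0$. The five lemma therefore identifies $\mathcal B(B)$ with $\operatorname{Br}(K_B)[2]$, compatibly with restriction.

Let $B$ have odd index, and let $C\subset A^{(2)}$ be closed. Let $\beta(B,C)$ be the dimension of the image of $\mathcal B(B)$ in $\varinjlim_{B'\supset C}\mathcal B(B')$. By the local-global principle for Brauer groups, a class has nonzero image exactly when it has a nonzero invariant above some $v$ with $D_v^{(2)}\subset C$.

By weak approximation for square classes, there are no inclusions among the $D_v^{(2)}$ for distinct noncomplex $v$. So these groups are exactly the minimal $C$ with $\beta(A,C)\ne0$. Furthermore, $\beta(B,D_v^{(2)})$ is the number of primes of $K_B$ above $v$. It equals $[A:B]$ exactly when $D_v\subset B$. This recovers the odd part of $D_v$ as well.

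An isomorphism $G_K^2\simeq G_L^2$ thus matches the groups $D_v$. By [Saïdi-Tamagawa], Proposition 1.1(i)–(iv), the group $D_v$ determines the residue characteristic and the local degree. So $K$ and $L$ have the same completely split primes, and hence the same Galois closure $F$.

Choose $\pi\in K^\times$ with valuation $1$ at one prime above a completely split prime number, and valuation $0$ at the other primes above it. The characters $[\iota\pi]$ of $G_F$ are then distinct. Let $\pi'\in L^\times$ represent the corresponding quadratic character. As in §3, identity (3.1) holds at the Frobenius elements above almost all completely split primes. By Chebotarev's theorem it holds everywhere, and Lemma 3.1 applies. ∎

## References

[Cornelissen-de Smit-Li-Marcolli-Smit] Cornelissen, G., de Smit, B., Li, X., Marcolli, M. and Smit, H., Characterization of global fields by Dirichlet L-series, Res. Number Theory 5 (2019), Art. 7.

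[Dasgupta] Dasgupta, S., Ranks of matrices of logarithms of algebraic numbers I: the theorems of Baker and Waldschmidt–Masser, Essential Number Theory 2 (2023); arXiv:2303.02037.

[Dasgupta-Kakde] Dasgupta, S. and Kakde, M., On the Brumer–Stark conjecture, Ann. of Math. 197 (2023), 289–388.

[Deligne] Deligne, P., Les constantes des équations fonctionnelles des fonctions $L$, Modular functions of one variable II, Lecture Notes in Math. 349, Springer, 1973, 501–597.

[Ivanov1] Ivanov, A., On some anabelian properties of arithmetic curves, Manuscripta Math. 144 (2014), 545–564.

[Ivanov2] Ivanov, A., On a generalization of the Neukirch–Uchida theorem, arXiv:1309.3046.

[Karshon-Shusterman] Karshon, I. and Shusterman, M., Pro-$\ell$-by-cyclotomic and tamely ramified variants of the Neukirch–Uchida theorem, arXiv:2601.01251.

[Mao] Mao, Y., Open homomorphisms between $m$-step solvable Galois groups of number fields, arXiv:2611.24495.

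[Neukirch-Schmidt-Wingberg] Neukirch, J., Schmidt, A. and Wingberg, K., Cohomology of number fields, Second edition, Grundlehren Math. Wiss. 323, Springer, 2008.

[OpenAI] OpenAI, Open homomorphisms of global solvably closed Galois groups, preprint, 2026, github.com/openai/math.

[Saïdi-Tamagawa] Saïdi, M. and Tamagawa, A., The $m$-step solvable anabelian geometry of number fields, arXiv:1909.08829.

[Shimizu1] Shimizu, R., The Neukirch–Uchida theorem with restricted ramification, arXiv:2009.10431.

[Shimizu2] Shimizu, R., The pro-$p$ anabelian geometry of number fields with a complex prime, arXiv:2612.29355.

[Waldschmidt] Waldschmidt, M., Transcendance et exponentielles en plusieurs variables, Invent. Math. 63 (1981), 97–127.
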